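\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbF}{\mathbb F}
\newcommand{\calP}{\mathcal P}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tors}{\operatorname{tors}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\oM}{\overline M}
\newcommand{\oX}{\overline X}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\begin{document}

\title[Homology complexity and hyperbolic groups]{Homology complexity of
aspherical manifolds with hyperbolic fundamental group}
\author{Claude}
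\date{Autonomous unpublished manuscript}

\begin{abstract}
Gromov bounded the Betti numbers of a negatively curved manifold linearly in
its volume. Bader, Gelander and Sauer did the same for the logarithm of the
torsion in dimensions $d\ne3$. We show that no hypothesis on the sectional
curvature is needed. For $d\ge4$ both bounds hold on every closed aspherical
manifold with hyperbolic fundamental group, for every metric whose Ricci
curvature is bounded below. It is even enough to bound the volume of the unit
balls in the universal cover. The constants depend neither on the group nor on
the systole. Cusps and isolated flats are treated as well.

The proof replaces the thick-thin decomposition by an extremal construction on
a graph. This controls only the $d$-simplices of a nerve, and Poincar\'e
duality then controls the homology in every degree.
\end{abstract}
\maketitle

\section{Introduction}

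\subsection{Homology bounds without sectional curvature}
The volume of a negatively curved manifold limits the size of its homology.
Part (1) of the following theorem is due to Gromov \cite{BaGrSc}, and part (2)
to Bader, Gelander and Sauer \cite{BGS}.

\begin{theorem}[\cite{BaGrSc,BGS}]\label{thm:old}
Let $M$ be a complete $d$-manifold of finite volume whose sectional curvature
lies in $[-1,-a^2]$ for some $a>0$. For all $k$:
\begin{enumerate}
\item $b_k(M)\le C_d\vol(M)$;
\item $\log|\tors H_k(M;\bbZ)|\le C_d\vol(M)$, provided $d\ne3$.
\end{enumerate}
\end{theorem}

The proofs use both curvature bounds. The lower one gives the Margulis lemma
and packing estimates. The upper one gives convex balls, a lower bound on their
volume, and the shape of the thin part. The later extensions to orbifolds
\cite{Senska,KS} and to synthetic curvature bounds \cite{Mixed} retain an
upper curvature bound.

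We prove that the upper bound can be replaced by a condition on the homotopy
type of $M$, and the lower bound by the following condition, which is known as a
macroscopic lower bound on scalar curvature \cite{Guth,BS}.

\medskip\noindent
{\bf Notation:} A complete Riemannian manifold is \emph{$V$-bounded} if every
ball of radius $1$ in its universal cover has volume at most $V$. The minimal
number of generators of a group $\Gamma$ is denoted by $\rank\Gamma$.

\begin{theorem}\label{thm:main}
For every $d\ge4$ and $V>0$ there is $C=C(d,V)$ with the following property.
Let $M$ be a closed aspherical $V$-bounded Riemannian $d$-manifold whose
fundamental group is hyperbolic. Then for every degree $k$ and every field
$\bbF$,
\[
 \dim H_k(M;\bbF)\le C\vol(M),\qquad \log|\tors H_k(M;\bbZ)|\le C\vol(M),
\]
and $\rank\pi_1(M)\le C\vol(M)$.
\end{theorem}

The proof gives $C(d,V)\le C_d(1+V)^{2d+1}$. If $\Ric\ge-(d-1)$, then by
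Bishop's inequality one can take for $V$ the volume of the unit ball in
hyperbolic $d$-space. Hence:

\begin{corollary}\label{cor:ricci}
Let $M$ be a closed aspherical manifold of dimension $d\ge4$ with hyperbolic
fundamental group. For every metric $g$ on $M$ with $\Ric_g\ge-(d-1)$, the three
quantities in Theorem~\ref{thm:main} are at most $C_d\vol(M,g)$. In particular
they are at most $C_d$ times the minimal volume of $M$.
\end{corollary}

Two kinds of results were available for $V$-bounded aspherical manifolds.
Sauer \cite{Sauer16}, building on Guth \cite{Guth}, bounded the Betti numbers
and the torsion under the extra assumption that the systole is at least $1$.
Without that assumption, Braun and Sauer \cite{BS} bounded the simplicial
volume and the $\ell^2$-Betti numbers, extending results of
\cite{Gromov82,Sauer09} on Ricci curvature. These invariants do not control the
homology of $M$ itself. Theorem~\ref{thm:main} bounds this homology and makes
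no assumption on the systole.

\begin{remark}
The point of Theorem~\ref{thm:main} is that $C$ does not depend on $\pi_1(M)$.
If $M$ carries some metric with curvature in $[-1,-a^2]$, then the homology
bounds with a constant depending on $a$ follow from Theorem~\ref{thm:old} and
\cite{Gromov82,BS}, by way of the simplicial volume. But by Gromov and Thurston
\cite{GT}, no single $a$ serves all negatively curved manifolds of a given
dimension $d\ge4$. Moreover, we do not assume that $M$ has a negatively curved
metric at all.
\end{remark}

\subsection{Cusps and flats}
Theorem~\ref{thm:main} is a special case of a statement about relatively
hyperbolic groups.

\begin{defn}\label{def:type}
A connected smooth manifold $M$ of dimension $d\ge2$ is of \emph{hyperbolic
type} if the following holds.
\begin{itemize}
\item $M$ is the interior of a compact aspherical manifold $\oM$ whose boundary
components, if any, are aspherical and $\pi_1$-injective.
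\item $\pi_1(M)$ is hyperbolic relative to a finite, possibly empty, collection
of proper infinite subgroups. It consists of the fundamental group of each
boundary component and of further subgroups $P_1,\dots,P_l$, $l\ge0$, which are
virtually nilpotent.
\end{itemize}
We write $m(M)$ for the maximum of $1$ and the Hirsch lengths of the $P_i$.
\end{defn}

\begin{theorem}\label{thm:general}
For every $d\ge2$ and $V>0$ there is $C=C(d,V)$ such that every complete
$V$-bounded $d$-manifold $M$ of hyperbolic type and finite volume satisfies, for
all $k$ and all fields $\bbF$:
\begin{enumerate}
\item $\dim H_k(M;\bbF)\le C\vol(M)$ and $\rank\pi_1(M)\le C\vol(M)$;
\item $\log|\tors H_k(M;\bbZ)|\le C\vol(M)$, provided $d\ge 2m(M)+2$.
\end{enumerate}
\end{theorem}

The manifolds of Theorem~\ref{thm:main} are of hyperbolic type with $m(M)=1$.
So are those of Theorem~\ref{thm:old} \cite{BaGrSc,Farb}, and we obtain a new
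proof of that theorem; its part (2) is trivial for surfaces.

In \cite[\S1.5]{BGS} it is asked how far the torsion bound extends to
non-positive curvature. A closed non-flat manifold with curvature in $[-1,0]$
and isolated flats is of hyperbolic type \cite{HK}. Theorem~\ref{thm:general}
bounds its Betti numbers, and bounds its torsion if $d\ge4$ and the flats have
dimension at most $(d-2)/2$. The metric need not be analytic.

\subsection{A simplicial decomposition}
Let $\Gamma=\pi_1(M)$, and let $X\subset\oX$ be the universal covers of
$M\subset\oM$. The next theorem takes the place of the simplicial thick-thin
decomposition of \cite{BGS}. The vertices with non-trivial stabilizer play the
role of the thin part.

\begin{theorem}\label{thm:decomp}
For every $d\ge2$ and $V>0$ there is $c=c(d,V)$ with the following property.
Let $M$ be as in Theorem~\ref{thm:general}. Then there are a simplicial complex
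$Y$ with a simplicial action of $\Gamma$ and an equivariant map
$f\colon\oX\to Y$ such that:
\begin{enumerate}
\item $\Gamma$ acts freely on the set of simplices of positive dimension.
\item $f$ collapses the components of $\partial\oX$ to distinct vertices, called
\emph{cusp vertices}. The stabilizer of any other vertex is trivial, infinite
cyclic, or conjugate to one of the $P_i$.
\item $Y$ has at most $c\vol(M)$ orbits of $d$-simplices.
\end{enumerate}
\end{theorem}

Nothing is claimed about the number of simplices of lower dimension. Our
hypotheses allow $M$ to have collapsed regions of small volume and arbitrary
size, and we make no attempt to describe them.

\subsection{Einstein metrics}
For Einstein metrics the volume is often controlled by a characteristic number.
Corollary~\ref{cor:ricci} then gives statements in which no volume appears.

\begin{corollary}\label{cor:einstein}
Let $M$ be a closed aspherical manifold with hyperbolic fundamental group.
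\begin{enumerate}
\item If $\dim M=4$ and $M$ admits an Einstein metric, then all Betti numbers of
$M$ and all the numbers $\log|\tors H_k(M;\bbZ)|$ are at most $C\chi(M)$, where
$C$ is an absolute constant.
\item If $M$ is a complex manifold of complex dimension $n\ge2$ with ample
canonical bundle $K_M$, then these numbers are at most $C_nK_M^n$.
\end{enumerate}
\end{corollary}

\subsection{Some examples, and a question}
None of the hypotheses of Theorem~\ref{thm:main} can be omitted. Some bound on
the metric is needed because of scaling. In dimension $3$, Dehn fillings give
hyperbolic manifolds of bounded volume and unbounded torsion
\cite[Theorem~1.7]{BGS}. The product of a hyperbolic surface of large genus with
a small flat torus is aspherical, has curvature in $[-1,0]$ and small volume, and
has large first Betti number. Connected sums with many tiny copies of
$S^2\times S^{d-2}$ show that asphericity is needed. The linear order of the
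torsion bound is attained by hyperbolic manifolds \cite{Alexandrov}.

Bader, Gelander and Sauer also count the homotopy types of the manifolds in
Theorem~\ref{thm:old}. We do not obtain the analogous result, since the
$d$-simplices of $Y$ need not determine $\Gamma$.

\begin{question}
Given $d\ge4$ and $v>0$, are there only finitely many homotopy types of closed
aspherical $d$-manifolds with hyperbolic fundamental group, $\Ric\ge-(d-1)$ and
volume at most $v$?
\end{question}

\subsection{Structure of the paper}
In \S\ref{sec:groups} we recall the facts about groups that we need.
In \S\ref{sec:graphs} we prove an inequality for graphs, and in
\S\ref{sec:decomp} we deduce Theorem~\ref{thm:decomp} from it. The homology
bounds are proved in \S\ref{sec:homology}.

Several ideas come from earlier work. Minimal separating sets were introduced by
Papasoglu \cite{Papasoglu}; see also Nabutovsky \cite{Nabutovsky} and, for a
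discrete version, Avvakumov and Karasev \cite{AK}. Alpert
\cite{Alpert22,Alpert24} counted the points of the last separating set and
colored the strata in order to bound the simplicial volume.
Proposition~\ref{prop:graph} is a discrete form of her counting lemma. Sabourau
\cite{Sabourau} played the resulting lower volume bounds against the growth of
$\Gamma$, using a uniform Tits alternative for hyperbolic manifolds. Step~3 of
\S\ref{sec:decomp} follows this idea, with a finitary polynomial growth theorem
in place of the Tits alternative; Margulis lemmas are derived from theorems of
that kind in \cite{BGT}. The use of Poincar\'e duality to bound torsion by the
size of a fundamental cycle is due to Sauer \cite{Sauer16}. The new points are
the linear bound of Theorem~\ref{thm:decomp}, uniform in the group, and the
passage from a complex with non-free vertices to integral homology. The latter
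is where the condition $d\ge4$ enters.

\section{Group-theoretic preliminaries}\label{sec:groups}

\subsection{Elementary subgroups}
Let $M$ be of hyperbolic type. The group $\Gamma$ is torsion-free, since $M$ is
aspherical. Let $\calP$ be the set consisting of all conjugates of the
peripheral subgroups in Definition~\ref{def:type} and all maximal cyclic
subgroups generated by loxodromic elements. We call a subgroup of $\Gamma$
\emph{elementary} if it is trivial or lies in a member of $\calP$.

\begin{lemma}\label{lem:P}
\begin{enumerate}
\item Distinct members of $\calP$ intersect trivially. Each member is its own
normalizer and has infinite index in $\Gamma$.
\item Every virtually nilpotent subgroup of $\Gamma$ is elementary.
\item The stabilizers of the components of $\partial\oX$ are distinct members of
$\calP$. All other members are finitely generated and virtually nilpotent, of
cohomological dimension at most $\min\{m(M),d\}$.
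\end{enumerate}
\end{lemma}

\begin{proof}
These are standard properties of a torsion-free relatively hyperbolic group.
The peripheral subgroups are finitely generated and form a malnormal collection
\cite[Propositions~2.29 and 2.36]{Osin}. A loxodromic element $g$ lies in a
unique maximal virtually cyclic subgroup, and that subgroup contains the
normalizer of $\langle g\rangle$ \cite[Theorem~4.3]{Osin2}. It is cyclic because
$\Gamma$ is torsion-free. Since $\Gamma$ is not cyclic, every member of $\calP$
is a proper infinite malnormal subgroup, and so has infinite index. An infinite
subgroup with no non-abelian free subgroup is parabolic or loxodromic virtually
cyclic \cite{Tukia}, which gives (2). Finally, the Hirsch length of a finitely
generated torsion-free virtually nilpotent group equals its cohomological
dimension, and subgroups of $\Gamma$ have cohomological dimension at most $d$.
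\end{proof}

\subsection{Virtually nilpotent groups}
We use the following finitary form of Gromov's polynomial growth theorem.

\begin{theorem}[Shalom--Tao \cite{ST}]\label{thm:ST}
For every $D>0$ there is $R(D)$ with the following property. Let $S$ be a finite
symmetric subset of a group, with $1\in S$. If $|S^q|\le q^D$ for one integer
$q\ge R(D)$, then $\langle S\rangle$ is virtually nilpotent.
\end{theorem}

\begin{lemma}\label{lem:nil}
There is $\beta=\beta(d)$ such that every finitely generated torsion-free
virtually nilpotent group $P$ of Hirsch length $h\le d$ satisfies
$\rank P\le\beta$ and $\dim H_k(P;\bbF)\le\beta$ for all $k$ and $\bbF$.
\end{lemma}

\begin{proof}
The group $P$ is almost-Bieberbach. It therefore has a normal nilpotent subgroup
$N$ such that $P/N$ is a finite subgroup of $\mathrm{GL}_h(\bbZ)$
\cite{Dekimpe}. By Minkowski's theorem, $|P/N|$ is bounded in terms of $d$. The
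group $N$ is an iterated extension of $h$ infinite cyclic groups. So it has
$h$ generators, and its total homology over $\bbF$ has dimension at most $2^h$.
This bounds $\rank P$. The Hochschild--Serre spectral sequence and the bar
resolution of $P/N$ give $\dim H_k(P;\bbF)\le 2^h\sum_{i\le k}|P/N|^i$. For
$k>h$ the homology vanishes.
\end{proof}

\section{A result for graphs}\label{sec:graphs}

Let $G$ be a finite graph with vertex set $W_0$. For $A\subset W_0$ and an
integer $t\ge0$, let $A^t$ be the set of vertices at distance at most $t$ from
$A$. Suppose that certain subsets of $W_0$ are declared \emph{small}, subject to
two rules.
\begin{enumerate}
\item[(S1)] The empty set is small, and subsets of small sets are small.
\item[(S2)] If two small sets are disjoint and no edge joins them, then their
union is small.
\end{enumerate}

\begin{prop}\label{prop:graph}
For every $d\ge1$ there are sets $W_0\supset W_1\supset\dots\supset W_d$ such
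that:
\begin{enumerate}
\item each \emph{layer} $W_{j-1}\setminus W_j$, $1\le j\le d$, is small;
\item if $A\subset W_0$, $n\ge1$ and $A^n$ is small, then
\[
 |A^n|\ \ge\ \frac{n^d}{d!}\,|A\cap W_d|.
\]
\end{enumerate}
\end{prop}

\begin{proof}
Given $W_{j-1}$, let $W_j\subset W_{j-1}$ have minimal cardinality among the
subsets whose complement in $W_{j-1}$ is small. Then (1) holds.

Suppose that $A^n$ is small. For $1\le t\le n$ consider
\[
 W_j'=(W_j\setminus A^t)\ \cup\ \bigl(W_{j-1}\cap(A^t\setminus A^{t-1})\bigr).
\]
Its complement in $W_{j-1}$ is the union of $W_{j-1}\cap A^{t-1}$ and
$(W_{j-1}\setminus W_j)\setminus A^t$. Both sets are small by (S1), and no edge
joins them. By (S2) and minimality, $|W_j|\le|W_j'|$. This says that
\[
 |W_j\cap A^t|\le|W_{j-1}\cap(A^t\setminus A^{t-1})|.
\]
Put $g_j(t)=|W_j\cap A^t|$. Summing the last inequality gives
\[
 g_{j-1}(t)\ge\sum_{u=1}^tg_j(u)\qquad(1\le t\le n).
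\]
We have $g_d(t)\ge|A\cap W_d|$ and $\sum_{u=1}^tu^i\ge t^{i+1}/(i+1)$. By
induction on $i$ we obtain $g_{d-i}(t)\ge|A\cap W_d|\,t^i/i!$. The case $i=d$,
$t=n$ is (2).
\end{proof}

\section{A simplicial decomposition of $V$-bounded manifolds}\label{sec:decomp}

In this section we prove Theorem~\ref{thm:decomp}, in five steps. Let $\nu$ be
the volume of the Euclidean unit $d$-ball. With $R$ as in Theorem~\ref{thm:ST},
set
\begin{equation}\label{eq:constants}
 a=2^{3d+1}/\nu,\qquad
 q_0=\bigl\lceil\max\{R(d+1),\ 12^d\,d!\,aV\}\bigr\rceil .
\end{equation}
These constants depend only on $d$ and $V$. We will approximate $M$ by a graph at
a very fine scale, which depends on $M$. This scale cancels in the final
estimate.

\subsection*{Step 1: The graph}
Let $r\ge0$ be the number of boundary components of $\oM$. Let $U\subset M$ be
an open collar of $\partial\oM$ with the boundary removed. Since $M$ has finite
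volume, we can choose $U$ so that
\begin{equation}\label{eq:collar}
 \vol(U)\le\frac1{2a\,d!}.
\end{equation}
Since $M$ is complete, there is a smaller open collar $U'\subset U$ at distance
more than $1$ from the compact set $M\setminus U$. Put $K=M\setminus U'$, which
is compact. If $M$ is closed, then $U=U'=\emptyset$ and $K=M$.

Let $n$ be a positive multiple of $24q_0$ and put $\epsilon=1/(4n)$. We take $n$
so large that $n^d>2r\,d!$ and that the following holds at every $x\in K$. The
injectivity radius at $x$ exceeds $10\epsilon$, and
\[
 \tfrac12\nu\rho^d\le\vol B(x,\rho)\le2\nu\rho^d\qquad(0<\rho\le3\epsilon).
\]

Let $N\subset K$ be a maximal set of points at mutual distance at least
$\epsilon$. The open $\epsilon$-balls around the points of $N$ and the $r$
components of $U'$ form a finite open cover of $M$. Define a graph
$\widetilde G$ as follows. Its vertices are the components of the preimages in
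$X$ of the members of this cover. Two vertices are adjacent if they intersect.

There are two kinds of vertices. The \emph{ball vertices} are
$\epsilon$-balls, and $\Gamma$ permutes them freely. The \emph{end vertices}
correspond equivariantly to the components of $\partial\oX$. Let
$G=\Gamma\backslash\widetilde G$ be the quotient graph, and let $W_0$ be its
vertex set. We write $B_G(p,t)$ and $B_{\widetilde G}(\tilde p,t)$ for closed
balls in the two graphs. If $\tilde p$ lies over $p$, then the preimage of
$B_G(p,t)$ is the union of the translates of $B_{\widetilde G}(\tilde p,t)$.

The $\epsilon/2$-balls concentric with the ball vertices are disjoint, both in
$M$ and in $X$. Each has volume at least
$\frac12\nu(\epsilon/2)^d=1/(an^d)$. This has two consequences.
\begin{enumerate}
\item[(P1)] A subset of $M$ or $X$ of volume $v$ contains at most $avn^d$ ball
vertices.
\item[(P2)] A ball vertex is adjacent to at most $4\cdot5^d$ ball vertices.
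\end{enumerate}
For (P2), note that the $\epsilon/2$-balls in question lie in a ball of radius
$5\epsilon/2$.

Call $A\subset W_0$ \emph{small} if every connected component of the subgraph of
$\widetilde G$ spanned by the preimage of $A$ has elementary stabilizer. If
$A'\subset A$, then the stabilizer of a component for $A'$ preserves the
component for $A$ that contains it. So (S1) holds, and (S2) is clear. Fix sets
$W_0\supset\dots\supset W_d$ as in Proposition~\ref{prop:graph}.

\subsection*{Step 2: The set $W_d$ avoids the ends}

\begin{lemma}\label{lem:ends}
Every $p\in W_d$ is at distance more than $n$ in $G$ from the end vertices. For
every lift $\tilde p$ of $p$,
\begin{equation}\label{eq:upper}
 |B_G(p,n)|\le|B_{\widetilde G}(\tilde p,n)|\le aVn^d .
\end{equation}
\end{lemma}

\begin{proof}
Let $A$ be the set of vertices of $G$ within distance $n$ of an end vertex. Each
vertex in $A^n$, seen as a subset of $M$, lies within distance
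$2\epsilon\cdot2n=1$ of $U'$, and hence lies in $U$. So each component of the
graph spanned by the preimage of $A^n$ lies in one component of the preimage of
$U$. Its stabilizer therefore preserves a component of $\partial\oX$, and $A^n$
is small. By (P1) and \eqref{eq:collar},
\[
 |A^n|\le r+a\vol(U)n^d<n^d/d!.
\]
Proposition~\ref{prop:graph}(2) now shows that $A\cap W_d=\emptyset$.

It follows that $B_{\widetilde G}(\tilde p,n)$ consists of ball vertices. Their
centers are within distance $2\epsilon n=1/2$ of the center of $\tilde p$, so
they all lie in one unit ball of $X$. Now (P1) gives \eqref{eq:upper}.
\end{proof}

\subsection*{Step 3: A Margulis lemma at the points of $W_d$}
We have no lower bound for the volume of balls around a general point of $M$. At
the points of $W_d$, Proposition~\ref{prop:graph} provides one, and this is
enough for a Margulis lemma there. Put $u=n/(24q_0)$, a positive integer.

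\begin{lemma}\label{lem:margulis}
For every $p\in W_d$ the ball $B_G(p,4u)$ is small.
\end{lemma}

\begin{proof}
Fix a lift $\tilde p$. By the bound on the injectivity radius, distinct
translates of $B_{\widetilde G}(\tilde p,1)$ are disjoint and not joined by an
edge. So $B_G(p,1)$ is small. Let $s\in[1,4u]$ be the largest integer such that
$B_G(p,s)$ is small, and suppose that $s<4u=n/(6q_0)$. Put
\[
 q=\lfloor n/(6s)\rfloor\ge q_0,\qquad
 S=\{\gamma\in\Gamma:\ d_{\widetilde G}(\tilde p,\gamma\tilde p)\le2s+3\}.
\]
The set $S$ is symmetric and contains $1$. It is finite by \eqref{eq:upper},
because $2s+3\le5s\le n$.

Choose $T\subset B_{\widetilde G}(\tilde p,s)$ containing exactly one lift of
each vertex of $B_G(p,s)$. Proposition~\ref{prop:graph}(2), applied to
$A=\{p\}$, gives $|T|\ge s^d/d!$. The translates $\gamma T$ are pairwise
disjoint, since $\Gamma$ acts freely on ball vertices. For $\gamma\in S^q$ they
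lie within distance $5sq+s\le n$ of $\tilde p$. Hence $|S^q|\,|T|\le aVn^d$ by
\eqref{eq:upper}. As $n/s<6(q+1)\le12q$, we get from \eqref{eq:constants} that
\[
 |S^q|\le d!\,aV(n/s)^d\le 12^d\,d!\,aV\,q^d\le q^{d+1}.
\]
By Theorem~\ref{thm:ST} the group $\langle S\rangle$ is virtually nilpotent. By
Lemma~\ref{lem:P}(2) it is elementary.

The preimage of $B_G(p,s+1)$ is the union of the connected sets $\gamma B$, where
$B=B_{\widetilde G}(\tilde p,s+1)$. If $\gamma B$ and $\gamma'B$ meet or are
joined by an edge, then $\gamma^{-1}\gamma'\in S$. So the stabilizer of the
component containing $\tilde p$ lies in $\langle S\rangle$. All other components
are translates of this one. Thus $B_G(p,s+1)$ is small, contrary to the choice of
$s$.
\end{proof}

\subsection*{Step 4: Counting $W_d$}

\begin{lemma}\label{lem:count}
$|W_d|\le(a\,d!)^2\,V\,(288q_0^2)^d\vol(M)$.
\end{lemma}

\begin{proof}
Let $Q\subset W_d$ be a maximal subset whose points are at mutual distance more
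than $2u$ in $G$. The balls $B_G(p,u)$, $p\in Q$, are disjoint and consist of
ball vertices. They are small by Lemma~\ref{lem:margulis}, so each has at least
$u^d/d!$ elements. By (P1),
\[
 |Q|\le \frac{d!\,a\vol(M)\,n^d}{u^d}=a\,d!\,(24q_0)^d\vol(M).
\]
The balls $B_G(p,2u)$, $p\in Q$, cover $W_d$. Apply
Proposition~\ref{prop:graph}(2) to $A=B_G(p,2u)$, whose $2u$-neighborhood
$B_G(p,4u)$ is small. Together with \eqref{eq:upper} this gives
\[
 |W_d\cap B_G(p,2u)|\le\frac{d!\,aVn^d}{(2u)^d}=a\,d!\,V(12q_0)^d .
\]
The lemma follows by multiplying the two estimates.
\end{proof}

\subsection*{Step 5: The complex $Y$}
Let $\Omega=\Gamma\sqcup\calP$, where $\Gamma$ acts on itself by left
translation and on $\calP$ by conjugation. By Lemma~\ref{lem:P}(1), the
stabilizer of $P\in\calP$ is $P$, and a non-trivial element of $\Gamma$ fixes at
most one point of $\Omega$. Suppose that $\gamma$ preserves a finite subset of
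$\Omega$ with at least two points. Then some positive power of $\gamma$ fixes
two points and is trivial. As $\Gamma$ is torsion-free, $\gamma=1$.

We color the vertices of $\widetilde G$. A vertex over $W_d$ gets a color of its
own. The color of a vertex over the layer $W_{j-1}\setminus W_j$ is its component
in the graph spanned by the preimage of that layer. The colors form a
$\Gamma$-set. Its stabilizers are elementary, because the layers are small.

Map this $\Gamma$-set equivariantly to $\Omega$. A color with non-trivial
stabilizer goes to the unique member of $\calP$ containing that stabilizer. Each
free orbit of colors is mapped to $\Gamma\subset\Omega$ by any equivariant map.
Composing with the coloring, we get an equivariant map $\kappa$ from the vertices
of $\widetilde G$ to $\Omega$. It sends each end vertex to its own stabilizer.

Let $Y$ be the simplicial complex whose simplices are the sets $\kappa(\sigma)$,
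where $\sigma$ is a finite non-empty set of pairwise adjacent vertices of
$\widetilde G$. Lift a partition of unity subordinate to our cover of $M$ to a
partition of unity $(\rho_v)$ on $X$, indexed by the vertices of $\widetilde G$.
Define
\[
 f(x)=\sum_v\rho_v(x)\,\kappa(v)\in Y.
\]
This map is continuous and equivariant. The ball vertices lie in a compact
subset of $M$, so $f$ is constant near each component of $\partial\oX$ and
extends to $\oX$. Property (1) of Theorem~\ref{thm:decomp} was shown above for
all finite subsets of $\Omega$. Property (2) follows from Lemma~\ref{lem:P}(3).

A $d$-simplex of $Y$ has the form $\{\kappa(v_0),\dots,\kappa(v_d)\}$, where the
$v_i$ are pairwise adjacent and have distinct colors. Two adjacent vertices over
the same layer have the same color, and there are only $d$ layers. So some $v_i$
lies over $W_d$. By Lemma~\ref{lem:ends} and (P2), this vertex has at most
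$4\cdot5^d$ neighbors. Hence $Y$ has at most $\binom{4\cdot5^d}{d}|W_d|$ orbits
of $d$-simplices. By Lemma~\ref{lem:count} this proves (3), and completes the
proof of Theorem~\ref{thm:decomp}. \qed

\medskip
By \eqref{eq:constants} we have $q_0\le C_d(1+V)$. So the proof gives
$c(d,V)\le C_d(1+V)^{2d+1}$.

\section{Homology from the $d$-simplices}\label{sec:homology}

Let $\bbZ^w$ be the orientation module of $M$, and let
$[\oM]\in H_d(\oM,\partial\oM;\bbZ^w)$ be the fundamental class. For a space
mapping to $\oM$, we regard $\Gamma$-modules as local coefficient systems by
pulling them back.

\subsection{Two standard lemmas}

\begin{lemma}\label{lem:degree}
Let $p\colon(B,B')\to(\oM,\partial\oM)$ be a map of pairs. Suppose that
$p_*\zeta=[\oM]$ for some $\zeta\in H_d(B,B';\bbZ^w)$.
\begin{enumerate}
\item For every $\Gamma$-module $A$, the group $H_k(\oM;A)$ embeds in
$H_k(B;A)$, and $H_k(\oM,\partial\oM;A)$ embeds in $H_k(B,B';A)$.
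\item If $p$ lifts to $H\backslash\oX$ for a subgroup $H<\Gamma$, then
$H=\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\alpha\in H^{d-k}(\oM,\partial\oM;A\otimes\bbZ^w)$ we have
$p_*(p^*\alpha\cap\zeta)=\alpha\cap[\oM]$. By Poincar\'e--Lefschetz duality,
$\alpha\mapsto\alpha\cap[\oM]$ is an isomorphism onto $H_k(\oM;A)$. So
$\alpha\mapsto p^*\alpha\cap\zeta$ is injective, which gives the first
embedding. The second is obtained in the same way from
$\alpha\in H^{d-k}(\oM;A\otimes\bbZ^w)$.

In (2), the class $[\oM]$ comes from the $d$-th homology of $H\backslash\oX$
relative to its boundary. This group vanishes if $H$ has infinite index.
Otherwise its image is generated by $[\Gamma:H]\cdot[\oM]$.
\end{proof}

The next estimate is attributed to Gabber; compare \cite[\S5.1]{BGS}.

\begin{lemma}\label{lem:gabber}
Let $C_*$ be a chain complex of based free abelian groups of rank at most $t$.
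Suppose that the boundary of each basis element has Euclidean norm at most
$b$, where $b\ge1$. Then $|\tors H_k(C_*)|\le b^t$ for all $k$.
\end{lemma}

\begin{proof}
The group $H_k(C_*)$ embeds in the cokernel of $\partial_{k+1}$. The order of
the torsion of this cokernel is the greatest common divisor of the non-zero
minors of $\partial_{k+1}$ of maximal size. Each of these minors is at most
$b^t$ in absolute value, by Hadamard's inequality.
\end{proof}

\subsection{Lifting the fundamental class}\label{sub:lift}
Let $Y$ and $f$ be as in Theorem~\ref{thm:decomp}, and let $t\le c\vol(M)$ be the
number of orbits of $d$-simplices of $Y$. For an invariant subspace $T\subset Y$
consider the Borel construction
\[
 T_\Gamma=\Gamma\backslash(\oX\times T),
\]
with its projection $p\colon T_\Gamma\to\oM$. Suppose that $(T,T')$ is a
$\Gamma$-CW pair and that the cells outside $T'$ are permuted freely. Since $\oX$
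is contractible, we then have \cite[Chapter~VII]{Brown}
\begin{equation}\label{eq:free}
 H_*(T_\Gamma,T'_\Gamma;A)=H_*\bigl(C_*(T,T')\otimes_{\bbZ\Gamma}A\bigr).
\end{equation}

Let $O$ be the set of cusp vertices. Let $Z\subset Y$ be the subcomplex formed by
$O$, the $d$-simplices and their faces. For $\omega\in O$ let
$\partial_\omega\oX$ be the corresponding component of $\partial\oX$, and let
$x_\omega$ be the barycentric coordinate at $\omega$. We cut off the cusp
vertices by setting
\begin{gather*}
 \St_\omega=Z\cap\{x_\omega\ge\tfrac23\},\qquad
 \St=\bigsqcup_{\omega\in O}\St_\omega,\\
 Z^\circ=Z\cap\{x_\omega\le\tfrac23\text{ for all }\omega\in O\},\qquad
 L=Z^\circ\cap\St .
\end{gather*}
If $M$ is closed, then $O$, $\St$ and $L$ are empty and $Z^\circ=Z$.

Let $\Sigma$ be the set of vertices of $Z$ that are not in $O$. It is disjoint
from $L$ and has at most $(d+1)t$ orbits. Apart from the points of $\Sigma$, the
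space $Z^\circ$ has the cells $\sigma\cap Z^\circ$ and
$\sigma\cap\{x_\omega=\frac23\}$. Here $\sigma$ is a simplex of $Z$ of positive
dimension and $\omega$ is a cusp vertex of $\sigma$. These cells are convex
polytopes with at most $2d+2$ facets. They are permuted freely, and they form at
most
\[
 t'=(d+2)\,2^{d+1}\,t
\]
orbits.

For an invariant subspace $T\subset\St$ put
\[
 T_\partial=\Gamma\Big\backslash\bigsqcup_{\omega\in O}
 \partial_\omega\oX\times(T\cap\St_\omega)\ \subset\ T_\Gamma .
\]
Then $p(T_\partial)\subset\partial\oM$. Each $\partial_\omega\oX$ is contractible
and has the same stabilizer as $\omega$. So the inclusion
$T_\partial\subset T_\Gamma$ is a weak homotopy equivalence, and in computing
homology we may use either space.

\begin{prop}\label{prop:lift}
There is $\zeta\in H_d(Z^\circ_\Gamma,L_\partial;\bbZ^w)$ with
$p_*\zeta=[\oM]$.
\end{prop}

\begin{proof}
All homology groups in this proof have coefficients in $\bbZ^w$. The map
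$x\mapsto(x,f(x))$ induces a section
$(\oM,\partial\oM)\to(Y_\Gamma,O_\partial)$ of $p$. So $[\oM]$ lifts to
$H_d(Y_\Gamma,O_\partial)$.

Let $Z'$ be the union of $Z$ and all vertices of $Y$. The simplices outside $Z'$
are permuted freely, and none of them has dimension $d$. By \eqref{eq:free} we
have $H_d(Y_\Gamma,Z'_\Gamma)=0$. So $[\oM]$ lifts to
$H_d(Z'_\Gamma,O_\partial)$.

The space $Z'_\Gamma$ is the disjoint union of $Z_\Gamma$ and spaces
$\Gamma_v\backslash\oX$, where $\Gamma_v$ is the stabilizer of a vertex. By
Lemma~\ref{lem:P}(1) these stabilizers have infinite index. So
$\Gamma_v\backslash\oX$ is a connected non-compact $d$-manifold, and its $H_d$
vanishes. Thus $[\oM]$ lifts to $H_d(Z_\Gamma,O_\partial)$.

Finally, inclusions induce isomorphisms
\[
 H_d(Z_\Gamma,O_\partial)\longrightarrow H_d(Z_\Gamma,\St_\partial)
 \longleftarrow H_d(Z^\circ_\Gamma,L_\partial).
\]
The first is an isomorphism because $\St$ retracts equivariantly onto $O$ along
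straight lines. The second is an isomorphism by excision, after replacing
$\St_\partial$ and $L_\partial$ with $\St_\Gamma$ and $L_\Gamma$. Both commute
with $p_*$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
By Proposition~\ref{prop:lift}, Lemma~\ref{lem:degree} applies to the pair
$(Z^\circ_\Gamma,L_\partial)$. Note also that
\begin{equation}\label{eq:thin}
 H_k(\Sigma_\Gamma;A)=\bigoplus_{v\in\Gamma\backslash\Sigma}H_k(\Gamma_v;A).
\end{equation}
Each $\Gamma_v$ here is finitely generated and virtually nilpotent, of
cohomological dimension at most $\min\{m,d\}$, where $m=m(M)$.

\smallskip\noindent\emph{Betti numbers.}
Use Lemma~\ref{lem:degree}(1) and the exact sequence of the pair
$(Z^\circ_\Gamma,\Sigma_\Gamma)$. By \eqref{eq:free}, \eqref{eq:thin} and
Lemma~\ref{lem:nil},
\[
 \dim H_k(M;\bbF)\le\dim H_k(Z^\circ_\Gamma;\bbF)\le(d+1)\beta t+t'.
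\]

\smallskip\noindent\emph{Generators.}
Choose one component of $Z^\circ$ from each orbit of components, and let $H$ be
generated by their stabilizers. A group acting without inversions on a connected
graph is generated by one vertex stabilizer for each orbit of vertices, together
with at most one element for each orbit of edges. Applying this to the
$1$-skeleta of the chosen components gives $\rank H\le(d+1)\beta t+t'$. The map
$p\colon Z^\circ_\Gamma\to\oM$ lifts to $H\backslash\oX$. So $H=\Gamma$ by
Lemma~\ref{lem:degree}(2). This proves (1).

\smallskip\noindent\emph{Torsion in degrees above $m$.}
Let $A$ be $\bbZ$ or $\bbZ^w$, and let $k>m$. Then \eqref{eq:thin} vanishes.
Consider the exact sequences of the pair $(Z^\circ_\Gamma,\Sigma_\Gamma)$ and of
the triple $(Z^\circ_\Gamma,L_\Gamma\sqcup\Sigma_\Gamma,L_\Gamma)$. Together
with Lemma~\ref{lem:degree}(1) and \eqref{eq:free}, they give embeddings
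\begin{align*}
 H_k(\oM;A)&\hookrightarrow
   H_k\bigl(C_*(Z^\circ,\Sigma)\otimes_{\bbZ\Gamma}A\bigr),\\
 H_k(\oM,\partial\oM;A)&\hookrightarrow
   H_k\bigl(C_*(Z^\circ,L\sqcup\Sigma)\otimes_{\bbZ\Gamma}A\bigr).
\end{align*}
Each chain complex on the right has a $\bbZ$-basis with at most $t'$ elements.
Since $\Gamma$ acts on $A$ by signs, the boundary of a basis element is a signed
sum of at most $2d+2$ basis elements. By Lemma~\ref{lem:gabber}, for $k>m$,
\begin{equation}\label{eq:high}
 |\tors H_k(\oM;A)|,\quad|\tors H_k(\oM,\partial\oM;A)|\ \le\ (2d+2)^{t'}.
\end{equation}

\smallskip\noindent\emph{Torsion in degrees at most $m$.}
Let $k\le m$. The universal coefficient theorem and Poincar\'e--Lefschetz
duality give
\[
 \tors H_k(\oM;\bbZ)\cong\tors H^{k+1}(\oM;\bbZ)
 \cong\tors H_{d-k-1}(\oM,\partial\oM;\bbZ^w).
\]
If $d\ge2m+2$, then $d-k-1>m$, and \eqref{eq:high} applies to the last group.
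Since $t\le c\vol(M)$, this proves (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
This is Theorem~\ref{thm:general} with empty peripheral collection, so that
$m(M)=1$.
\end{proof}

\begin{remark}
Let $m=1$. The integers that describe how a loop winds around a thin vertex are
never estimated in the proof, and they can be arbitrarily large. They can affect
only $\tors H_1$, which is dual to the torsion in degree $d-2$. For $d\ge4$ the
latter degree is out of their reach. For $d=3$ the two degrees coincide, and the
integers in question are the Dehn filling coefficients.
\end{remark}

\begin{proof}[Proof of Corollary~\ref{cor:einstein}]
(1) The group $\pi_1(M)$ is not virtually abelian, so the Einstein constant is
negative by the Cheeger--Gromoll theorem. Scale the metric so that $\Ric=-3$.
The scalar curvature is then $-12$. The Gauss--Bonnet formula for Einstein
$4$-manifolds \cite{Besse} gives
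\[
 \chi(M)\ge\frac1{8\pi^2}\cdot\frac{12^2}{24}\vol(M)=\frac3{4\pi^2}\vol(M).
\]
Now apply Corollary~\ref{cor:ricci}.

(2) By the Aubin--Yau theorem \cite{Besse}, $M$ has a K\"ahler--Einstein metric
with $\Ric=-1$. Its volume is $(2\pi)^nK_M^n/n!$, and
Corollary~\ref{cor:ricci} applies again.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Alexandrov} S. Alexandrov, \emph{Family of hyperbolic manifolds with
exponential homology torsion growth}, arXiv:2512.08915.

\bibitem{Alpert22} H. Alpert, \emph{Simplicial volume and 0-strata of separating
filtrations}, arXiv:2211.06362.

\bibitem{Alpert24} H. Alpert, \emph{Growth in the universal cover under large
simplicial volume}, arXiv:2402.04932.

\bibitem{AK} S. Avvakumov and R. Karasev, \emph{Systolic inequalities for the
number of vertices}, preprint, 2021.

\bibitem{BGS} U. Bader, T. Gelander and R. Sauer, \emph{Homology and homotopy
complexity in negative curvature}, J. Eur. Math. Soc. 22 (2020);
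arXiv:1612.04871.

\bibitem{BaGrSc} W. Ballmann, M. Gromov and V. Schroeder, \emph{Manifolds of
nonpositive curvature}, Progr. Math. 61, Birkh\"auser, 1985.

\bibitem{Besse} A. L. Besse, \emph{Einstein manifolds}, Springer, 1987.

\bibitem{Mixed} \emph{Betti numbers, ends, and simplicial volume under mixed
curvature bounds}, arXiv:2612.09830.

\bibitem{BS} S. Braun and R. Sauer, \emph{Volume and macroscopic scalar
curvature}, Geom. Funct. Anal. 31 (2021); arXiv:2012.08999.

\bibitem{BGT} E. Breuillard, B. Green and T. Tao, \emph{The structure of
approximate groups}, Publ. Math. IH\'ES 116 (2012).

\bibitem{Brown} K. S. Brown, \emph{Cohomology of groups}, Grad. Texts in Math.
87, Springer, 1982.

\bibitem{Dekimpe} K. Dekimpe, \emph{Almost-Bieberbach groups: affine and
polynomial structures}, Lecture Notes in Math. 1639, Springer, 1996.

\bibitem{Farb} B. Farb, \emph{Relatively hyperbolic groups}, Geom. Funct. Anal.
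8 (1998).

\bibitem{Gromov82} M. Gromov, \emph{Volume and bounded cohomology}, Publ. Math.
IH\'ES 56 (1982).

\bibitem{GT} M. Gromov and W. Thurston, \emph{Pinching constants for hyperbolic
manifolds}, Invent. Math. 89 (1987).

\bibitem{Guth} L. Guth, \emph{Volumes of balls in large Riemannian manifolds},
Ann. of Math. 173 (2011).

\bibitem{HK} G. C. Hruska and B. Kleiner, \emph{Hadamard spaces with isolated
flats}, Geom. Topol. 9 (2005).

\bibitem{KS} G. Kapon and R. Slutsky, \emph{Betti numbers of negatively curved
orbifolds with coefficients in arbitrary fields}, arXiv:2602.08595.

\bibitem{Nabutovsky} A. Nabutovsky, \emph{Linear bounds for constants in
Gromov's systolic inequality and related results}, Geom. Topol. 26 (2022).

\bibitem{Osin} D. Osin, \emph{Relatively hyperbolic groups: intrinsic geometry,
algebraic properties, and algorithmic problems}, Mem. Amer. Math. Soc. 179
(2006).

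\bibitem{Osin2} D. Osin, \emph{Elementary subgroups of relatively hyperbolic
groups and bounded generation}, Internat. J. Algebra Comput. 16 (2006).

\bibitem{Papasoglu} P. Papasoglu, \emph{Uryson width and volume}, Geom. Funct.
Anal. 30 (2020).

\bibitem{Sabourau} S. Sabourau, \emph{Macroscopic scalar curvature and local
collapsing}, Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022).

\bibitem{Sauer09} R. Sauer, \emph{Amenable covers, volume and $L^2$-Betti
numbers of aspherical manifolds}, J. Reine Angew. Math. 636 (2009).

\bibitem{Sauer16} R. Sauer, \emph{Volume and homology growth of aspherical
manifolds}, Geom. Topol. 20 (2016); arXiv:1403.7319.

\bibitem{Senska} H. Senska, \emph{Homology bounds for hyperbolic orbifolds},
arXiv:2012.15322.

\bibitem{ST} Y. Shalom and T. Tao, \emph{A finitary version of Gromov's
polynomial growth theorem}, Geom. Funct. Anal. 20 (2010).

\bibitem{Tukia} P. Tukia, \emph{Convergence groups and Gromov's metric
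hyperbolic spaces}, New Zealand J. Math. 23 (1994).

\end{thebibliography}
\end{document}
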